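\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fA}{\mathfrak A}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ldss}{\mathcal L(s',s)}
\let\epsilon\varepsilon
\let\phi\varphi
\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[Smooth operators and quasi-equivalence]{Subalgebras of the algebra of smooth operators and a counterexample to the Quasi-equivalence Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cia\'s described the closed commutative ${}^*$-subalgebras of the algebra $\ldss$ of smooth operators. We extend this description to all closed ${}^*$-subalgebras. We then construct continuum many pairwise nonisomorphic closed commutative ${}^*$-subalgebras which are all isomorphic as Fr\'echet spaces. This disproves Mityagin's Quasi-equivalence Conjecture for bases of nuclear Fr\'echet spaces, already for closed subspaces of $s$. The same space refutes Bessaga's conjecture, and it has a complemented subspace without a basis, which answers a question of Pe{\l}czy\'nski in the negative.
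\end{abstract}

\maketitle

\section{Introduction}

Let $s$ be the space of rapidly decreasing sequences and $s'$ its dual. The continuous operators from $s'$ to $s$ form the Fr\'echet ${}^*$-algebra $\ldss$ of \emph{smooth operators}, which we identify with the matrix algebra
\[\cK_\infty:=\Big\{(x_{j,k})_{j,k\in\N}\colon\sup_{j,k}|x_{j,k}|(jk)^p<\infty\text{ for all }p\in\N\Big\}.\]
We answer three questions.
\begin{enumerate}
\item[(A)] Which Fr\'echet ${}^*$-algebras, commutative or not, are isomorphic to closed ${}^*$-subalgebras of $\ldss$ (Theorem \ref{th_main})?
\item[(B)] Is a closed commutative ${}^*$-subalgebra of $\ldss$ determined by its underlying Fr\'echet space (Theorem \ref{th_qe})?
\item[(C)] Does every complemented subspace of such a commutative algebra have a basis (Theorem \ref{th_qe})?
\end{enumerate}

The commutative case of (A) is the main theorem of Cia\'s \cite[Th.~4]{C}, which builds on \cite{C1,C2}. In infinite dimensions one obtains exactly the nuclear K\"othe algebras on which the $\ell_2$-norm is dominating. We prove that in general one obtains exactly the nuclear algebras $E$ with a dominating $C^*$-norm whose completion $\fA$ satisfies $E\fA E\subset E$. The last condition holds automatically for K\"othe algebras. Our proof relies on the embedding theorem \cite[Th.~14]{C}. For the related, more restrictive situation in which $E$ is an ideal of a $C^*$-algebra, see Schweitzer \cite{Sch}.

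Questions (B) and (C) are cases of classical problems on nuclear spaces. The Quasi-equivalence Conjecture, posed by Mityagin \cite{Mit} in 1961, says that a basis of a nuclear Fr\'echet space is unique up to a permutation, a rescaling and an automorphism. By \cite[Th.~15]{C}, its restriction to closed subspaces of $s$ is equivalent to a positive answer to (B). The conjecture is true for nuclear power series spaces \cite{Mit} and, by a theorem of Crone and Robinson \cite{CR} obtained also by Kondakov, for spaces with a regular basis. See \cite{CTZ,Zob} for further work. Bessaga \cite{Bes} conjectured that a basis of a complemented subspace of a nuclear K\"othe space is always quasi-equivalent to a subsequence of the canonical basis.

Pe{\l}czy\'nski \cite{Pel} asked in 1970 whether a complemented subspace of a nuclear Fr\'echet space with a basis must have a basis. Dronov and Kaplitskii \cite{DK} (see also Vogt \cite{V}) proved this for nuclear spaces with the property (DN) and a regular basis, in particular for $s$. Krone and Walldorf \cite{KW} proved it for complemented subspaces which decompose into blocks of bounded dimension.

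We show that the answers to (B) and (C) are negative. One closed subspace of $s$ with a basis is a counterexample to both conjectures and to Pe{\l}czy\'nski's question.

The main step is finite-dimensional (Lemma \ref{lem_compress}). A set of rows of a K\"othe matrix which increase strictly on two intervals of columns can span a complemented subspace of a space with far fewer such rows, all its other rows having a long plateau in one of the intervals. The proof repeatedly writes an identity matrix as a matrix of rank one minus two triangular matrices, and uses one interval for each triangle. Ramsey's theorem makes the repetition possible. The underlying question, whether an invertible matrix with order constraints on it and on its inverse yields a matching, also arises in Bjerkevik's work on persistence modules \cite{Bj}, and this analogy guided the construction.

\section{Preliminaries}

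We write $\N=\{1,2,\dots\}$, $\N_0=\N\cup\{0\}$ and $[n]=\{1,\dots,n\}$. Fundamental systems of seminorms are increasing and indexed by $\N$. The letter $C$ denotes a constant which may change from line to line. For two sequences $f=(f_p)$, $g=(g_p)$ of nonnegative functions on a set, $f\prec g$ means
\[\forall p\;\exists q\;\exists C>0\quad f_p\le Cg_q,\]
and $f\sim g$ means $f\prec g\prec f$. We put $f^2:=(f_p^2)$.

With $\Delta:=\operatorname{diag}(1,2,\dots)$, the norms of $s$ are $|\xi|_p:=\|\Delta^p\xi\|_{\ell_2}$. Each of the systems
\begin{equation}\label{eq_norms}
\sup_{j,k}|x_{j,k}|(jk)^p,\qquad\|\Delta^px\Delta^p\|_{\ell_2\to\ell_2},\qquad\big(\|\Delta^px\|_{HS}^2+\|\Delta^px^*\|_{HS}^2\big)^{1/2}
\end{equation}
defines $\cK_\infty$ and its topology, where $HS$ refers to the Hilbert--Schmidt norm. As a Fr\'echet space, $\cK_\infty$ is isomorphic to $s$.

\begin{Def}
A continuous norm $\|\cdot\|$ on a Fr\'echet space with seminorms $\|\cdot\|_p$ is \emph{dominating} if for every $p$ there are $q,C$ with $\|x\|_p^2\le C\|x\|\,\|x\|_q$ for all $x$. A space with such a norm has the \emph{property} (DN).
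\end{Def}

\begin{Def}
Basic sequences $(x_j)$ and $(y_j)$ are \emph{quasi-equivalent} if, for some permutation $\sigma$ and nonzero scalars $\lambda_j$, the map $x_j\mapsto\lambda_jy_{\sigma(j)}$ extends to an isomorphism of their closed linear spans.
\end{Def}

For a K\"othe matrix $A=(a_{j,p})$ with a countable set of rows, $\lambda(A)$ is the space of all $\xi$ such that $|\xi|_{A,p}:=\sum_j|\xi_j|a_{j,p}<\infty$ for all $p$. Its canonical basis is $(e_j)$, and algebra operations on it are pointwise. It is nuclear if and only if for every $p$ there is $q$ with $\sum_ja_{j,p}/a_{j,q}<\infty$. In that case the weighted $\ell_1$-norms may be replaced by weighted $\ell_2$- or $\sup$-norms.

\begin{Th}[Cia\'s {\cite[Th.~4 and Th.~14]{C}}]\label{th_cias}\
\begin{enumerate}
\item[\upshape(a)] $\lambda(A)$ is isomorphic as a Fr\'echet ${}^*$-algebra to a closed commutative ${}^*$-subalgebra of $\ldss$ if and only if it is nuclear, $\inf_ja_{j,p}>0$ for some $p$, and $A^2\prec A$.
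\item[\upshape(b)] If $X$ is a nuclear Fr\'echet space with a dominating Hilbert norm $\|\cdot\|$, then some topological embedding $V\colon X\to s$ satisfies $\|Vx\|_{\ell_2}=\|x\|$ for all $x$.
\end{enumerate}
\end{Th}

We use the following standard properties of a nuclear Fr\'echet space (see \cite[\S28]{MeV}). It has a fundamental system of Hilbert seminorms, and its bounded sets are relatively compact. Since nuclear maps are absolutely summing, for every $p$ there are $q,C$ such that all finite families $(z_k)$ satisfy
\begin{equation}\label{eq_summing}
\sum_k\|z_k\|_p\le C\max_{|\epsilon_k|=1}\Big\|\sum_k\epsilon_kz_k\Big\|_q.
\end{equation}
By the Dynin--Mityagin theorem \cite[Th.~28.12]{MeV}, if $(x_k)$ is a basis with coefficient functionals $x_k'$, then for every $p$ there are $q,C$ such that
\begin{equation}\label{eq_DM}
\sum_k|x_k'(x)|\,\|x_k\|_p\le C\|x\|_q\quad\text{for all }x.
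\end{equation}

Finally, we need a structure theorem obtained by combining \cite{Yl} with \cite[Th.~1.4.5]{Arv}.

\begin{Th}\label{th_compact}
Let $\fA$ be a $C^*$-algebra such that $z\mapsto xzx$ is a compact operator on $\fA$ for every $x\in\fA$. Then $\fA$ is ${}^*$-isomorphic to a $c_0$-sum of algebras $\cK(H_\iota)$ of all compact operators on Hilbert spaces.
\end{Th}

\section{Closed ${}^*$-subalgebras of $\ldss$}

The following theorem answers Question (A).

\begin{Th}\label{th_main}
For a Fr\'echet ${}^*$-algebra $E$ the following are equivalent:
\begin{enumerate}
\item[\upshape(1)] $E$ is isomorphic as a Fr\'echet ${}^*$-algebra to a closed ${}^*$-subalgebra of $\ldss$;
\item[\upshape(2)] $E$ is nuclear and has a dominating $C^*$-norm $\|\cdot\|$ such that
\begin{equation}\label{eq_H}
\forall p\;\exists q,C\;\forall x,y,z\in E\quad\|xzy\|_p\le C\|x\|_q\,\|z\|\,\|y\|_q;
\end{equation}
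\item[\upshape(3)] $E$ is nuclear and has a dominating $C^*$-norm whose completion $\fA$ satisfies $E\fA E\subset E$.
\end{enumerate}
\end{Th}

\begin{Rem}
On a nuclear K\"othe algebra the only possible continuous $C^*$-norm is the $\sup$-norm. It is continuous and dominating exactly when $\inf_ja_{j,p}>0$ for some $p$ and $A^2\prec A$, and then $E\fA E\subset E$ is obvious. So Theorem \ref{th_main} contains Theorem \ref{th_cias}(a). In general the inclusion cannot be omitted, as the algebra of smooth functions on the circle shows.
\end{Rem}

Conditions (2) and (3) are equivalent. Indeed, by completeness of $E$, (2) gives $xzy\in E$ and \eqref{eq_H} for all $z\in\fA$. Conversely, under (3) the product $E\times\fA\times E\to E$ is separately continuous by the closed graph theorem, hence jointly continuous.

In the next two lemmas we assume (2), and we take the $\|\cdot\|_p$ to be Hilbert norms with $\|\cdot\|_p\ge\|\cdot\|$. For $x\in E$, the map $z\mapsto xzx$ sends the unit ball of $\fA$ to a bounded subset of $E$, so it is compact on $\fA$. By density the same holds for $x\in\fA$. By Theorem \ref{th_compact} we may therefore take $\fA$ to be the $c_0$-sum of algebras $\cK(H_\iota)$, $H_\iota\ne0$, acting on $H:=\bigoplus_\iota H_\iota$.

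Write $\xi\otimes\eta:=\langle\cdot,\eta\rangle\xi$. Let $\Sigma$ be the set of unit vectors $\xi\in\bigcup_\iota H_\iota$ with $\xi\otimes\xi\in E$, and put $w_p(\xi):=\|\xi\otimes\xi\|_p$. Then $w_p\ge1$, and $w^2\prec w$ because $\|\cdot\|$ is dominating. If $\xi,\eta\in\Sigma\cap H_\iota$, then $\xi\otimes\eta=(\xi\otimes\xi)(\xi\otimes\eta)(\eta\otimes\eta)\in E$ and
\begin{equation}\label{eq_rankone}
\|\xi\otimes\eta\|_p\le Cw_q(\xi)w_q(\eta),
\end{equation}
with $q,C$ depending only on $p$.

Every $x\in E$ has a Schmidt expansion $x=\sum_kt_k\,\xi_k\otimes\eta_k$, where $t_k>0$, the sequences $(\xi_k)$ and $(\eta_k)$ are orthonormal, and $\xi_k,\eta_k$ lie in a common $H_\iota$ for each $k$.

\begin{Lem}\label{lem_schmidt}\
\begin{enumerate}
\item[\upshape(a)] In every such expansion, $\xi_k,\eta_k\in\Sigma$.
\item[\upshape(b)] There are $r,C$ such that $\sum_k1/w_r(\zeta_k)\le C$ for every orthonormal sequence $(\zeta_k)$ in $\Sigma$.
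\item[\upshape(c)] If $N_p(x)^2:=\sum_kt_k^2\big(w_p(\xi_k)+w_p(\eta_k)\big)$, then $(N_p)\sim(\|\cdot\|_p)$ on $E$, whichever expansions are chosen.
\end{enumerate}
\end{Lem}

\begin{proof}
For $|\epsilon_k|\le1$ we have
\[\sum_{k\le n}\epsilon_kt_k^2\,\xi_k\otimes\xi_k=x\Big(\sum_{k\le n}\epsilon_k\,\eta_k\otimes\eta_k\Big)x^*,\]
and the middle factor lies in the unit ball of $\fA$. Hence $\xi_k\in\Sigma$, and \eqref{eq_summing} and \eqref{eq_H} give $\sum_kt_k^2w_p(\xi_k)\le C\|x\|_q^2$. Applying this to $x^*$ as well, we obtain (a) and $(N_p)\prec(\|\cdot\|_p)$.

Let $\zeta_1,\dots,\zeta_n\in\Sigma$ be orthonormal and $x:=\sum_k\zeta_k\otimes\zeta_k$. By the above, $n\le C\|x\|_q^2$ for a fixed $q$. Since $\|x\|=1$, three applications of the dominating norm inequality give a fixed $r$ with $\|x\|_q^8\le C\|x\|_r$. Thus $n^4\le Cn\max_kw_r(\zeta_k)$. Consequently, the $n$-th smallest value of $w_r$ on a finite orthonormal set is at least $n^3/C$. This proves (b).

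Finally, \eqref{eq_rankone} gives
\[\sum_kt_k\|\xi_k\otimes\eta_k\|_p\le C\sum_kt_k\big(w_q(\xi_k)^2+w_q(\eta_k)^2\big).\]
By (b) and $w^2\prec w$,
\[\sum_kt_kw_q(\xi_k)^2\le\Big(\sum_kt_k^2w_q(\xi_k)^4w_r(\xi_k)\Big)^{1/2}\Big(\sum_k\frac1{w_r(\xi_k)}\Big)^{1/2}\le CN_{q'}(x)\]
for a suitable $q'$, and likewise for $(\eta_k)$. So the Schmidt series converges absolutely in $E$, necessarily to $x$, and $\|x\|_p\le CN_{q'}(x)$.
\end{proof}

\begin{Lem}\label{lem_V}
There is a linear isometry $V\colon H\to\ell_2$ such that $V\Sigma\subset s$ and $(|V\cdot|_p)\sim(w_p)$ on $\Sigma$.
\end{Lem}

\begin{proof}
Let $X_\iota$ be the set of scalar multiples of vectors in $\Sigma\cap H_\iota$. By Lemma \ref{lem_schmidt}(a) and the density of $E$ in $\fA$, it spans a dense subspace of $H_\iota$. For any $\eta\in\Sigma\cap H_\iota$, the identity
\begin{equation}\label{eq_square}
\xi\otimes\xi=(\xi\otimes\eta)(\xi\otimes\eta)^*
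\end{equation}
and the observation preceding \eqref{eq_rankone} show that $X_\iota=\{\xi\in H_\iota\colon\xi\otimes\eta\in E\}$. Hence $X_\iota$ is a linear space.

For each $p$ take $q$ from \eqref{eq_rankone}, and choose $\eta_{\iota,p}\in\Sigma\cap H_\iota$ with $w_q(\eta_{\iota,p})\le2\inf_{\Sigma\cap H_\iota}w_q$. On the algebraic direct sum $X_0$ of the spaces $X_\iota$, define Hilbert norms $\nu_p\ge\|\cdot\|_H$ by
\[\nu_p\Big(\sum_\iota\xi_\iota\Big)^2:=\sum_\iota\sum_{l\le p}\|\xi_\iota\otimes\eta_{\iota,l}\|_l^2.\]
On $\Sigma$ we have $\nu\prec w^2\prec w$ by \eqref{eq_rankone}, and $w^2\prec w\prec\nu^2$ by \eqref{eq_square}. Thus $\nu\sim w$ and $\nu^2\prec\nu$ on $\Sigma$. By homogeneity, for each $p$ there are $q,C$ such that
\begin{equation}\label{eq_DNX}
\nu_p(\xi)^2\le C\|\xi\|_H\,\nu_q(\xi)
\end{equation}
on all $X_\iota$. The Cauchy--Schwarz inequality extends this to $X_0$.

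Given $p$, choose $q\ge p$ with $\nu_p^2w_r\le C\nu_q^2$ on $\Sigma$, where $r$ comes from Lemma \ref{lem_schmidt}(b). Let $F$ be a finite sum of finite-dimensional subspaces of the spaces $X_\iota$. It has a basis $(\zeta_k)\subset\Sigma$ which is orthonormal in $H$ and orthogonal for $\nu_q$. The squared Hilbert--Schmidt norm of the identity $(F,\nu_q)\to(F,\nu_p)$ is
\[\sum_k\frac{\nu_p(\zeta_k)^2}{\nu_q(\zeta_k)^2}\le C\sum_k\frac1{w_r(\zeta_k)},\]
which is bounded independently of $F$. Hence the completion $X$ of $(X_0,(\nu_p))$ is nuclear.

Inequality \eqref{eq_DNX} passes to $X$. It shows that the continuous extension of $\|\cdot\|_H$ to $X$ is a norm, and a dominating one. Take $V\colon X\to s$ from Theorem \ref{th_cias}(b) and extend $V|_{X_0}$ to an isometry on $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
(1)$\Rightarrow$(2): The first system in \eqref{eq_norms} shows that the operator norm is dominating on $\cK_\infty$. The second gives \eqref{eq_H}, since $\|\Delta^pxzy\Delta^p\|\le\|\Delta^px\|\,\|z\|\,\|y\Delta^p\|$. These properties and nuclearity pass to closed ${}^*$-subalgebras.

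(2)$\Rightarrow$(1): With $V$ from Lemma \ref{lem_V}, the map $\Phi(x):=VxV^*$ is an injective ${}^*$-homomorphism, and
\[\|\Delta^p\Phi(x)\|_{HS}^2+\|\Delta^p\Phi(x)^*\|_{HS}^2=\sum_kt_k^2\big(|V\xi_k|_p^2+|V\eta_k|_p^2\big).\]
By Lemmas \ref{lem_schmidt}(c) and \ref{lem_V} and the relation $w^2\sim w$, the map $\Phi$ is a topological embedding of $E$ into $\cK_\infty$. Its range is complete, hence closed.
\end{proof}

\section{Failure of the Quasi-equivalence Conjecture}

We turn to Questions (B) and (C). This section does not use Section 3.

\begin{Th}\label{th_qe}
There is a closed subspace $X$ of $s$ with the following properties.
\begin{enumerate}
\item[\upshape(i)] $X$ has a family of continuum many bases, none of which is quasi-equivalent to another one, or even to a subsequence of another one.
\item[\upshape(ii)] There are continuum many closed commutative ${}^*$-subalgebras of $\ldss$ which are isomorphic to $X$ as Fr\'echet spaces and pairwise nonisomorphic as algebras.
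\item[\upshape(iii)] $X$ has a complemented subspace without a basis.
\end{enumerate}
\end{Th}

\begin{Rem}
By separability, the cardinality in (i) and (ii) is the largest possible. Part (iii) shows that regularity cannot be dropped from the theorem of \cite{DK}. The subspace we construct has a finite-dimensional decomposition, so the bound on the dimensions in \cite{KW} cannot be dropped either.
\end{Rem}

We first build finite blocks of a K\"othe matrix.

\begin{Def}
A \emph{profile} is a nondecreasing function $h\colon\N\to\N_0$. A \emph{type} is a pair $\mu=(m_1,m_2)$ of integers $\ge3$. Its \emph{windows} are $\{1,\dots,m_1\}$ and $\{m_1+1,\dots,m_1+m_2\}$. With respect to a given type, a profile is
\begin{itemize}
\item \emph{strict} if it is strictly increasing on each window;
\item \emph{flat} if it is constant on at least one window;
\item \emph{almost flat} if it takes at most two values on at least one window.
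\end{itemize}
A \emph{profiled set} is a finite set $I$ with a profile $h_i$ attached to each $i\in I$. We apply the three adjectives also to its elements. A linear map $T\colon\C^J\to\C^I$, where $J$ and $I$ are profiled sets, has \emph{order} $d$ if
\[T_{ij}\ne0\quad\Longrightarrow\quad h_i(p)\le h_j(p+d)\text{ for all }p.\]
\end{Def}

A map of order $d$ also has every larger order, and orders add under composition.

For $Y=\{y_1<\dots<y_L\}\subset\N$ and $P\subset[L]$, put $Y[P]:=\{y_l\colon l\in P\}$. The \emph{law} of a nonempty finite family is the distribution of a uniformly chosen member. Distances between laws are measured in $\ell_1$. Statements like the next lemma are known (see, e.g., \cite{GST}), and we include a short proof.

\begin{Lem}\label{lem_ramsey}
For every $L$ there is a nonempty finite family $(Y_\omega)_{\omega\in\Omega}$ of $L$-element subsets of $\N$ such that, for all $P,P'\subset[L]$ with $|P|=|P'|\ge1$, the laws of $(Y_\omega[P])_\omega$ and $(Y_\omega[P'])_\omega$ are at distance at most $1/L$.
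\end{Lem}

\begin{proof}
Let $\Pi$ be the set of these pairs $(P,P')$, and let $\mathcal S$ be the set of finite subsets of $\N$. To each $L$-element set $Y$ assign the vector
\[(\delta_{Y[P]}-\delta_{Y[P']})_{(P,P')\in\Pi}\]
in the real space $\ell_1(\Pi\times\mathcal S)$. Suppose that $0$ is not in the closed convex hull of these vectors. The Hahn--Banach theorem gives bounded real functions $f_{P,P'}$ on $\mathcal S$ with
\[\sum_{(P,P')\in\Pi}\big(f_{P,P'}(Y[P])-f_{P,P'}(Y[P'])\big)\ge1\quad\text{for all }Y.\]
Finitely many applications of Ramsey's theorem give an infinite subset of $\N$ on whose $|P|$-element subsets each $f_{P,P'}$ oscillates by less than $1/|\Pi|$. Any $Y$ inside this set violates the inequality.

Hence some convex combination with rational coefficients has norm less than $1/L$. Clearing denominators gives the family.
\end{proof}

\begin{Lem}\label{lem_compress}
For every type and every $\epsilon>0$ there are profiled sets $J,I$, a map $T\colon\C^J\to\C^I$ of order $1$ and a map $S\colon\C^I\to\C^J$ of order $0$ such that $ST=\id$ and
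\begin{enumerate}
\item[\upshape(a)] every element of $J$ is strict, and every element of $I$ is strict or flat;
\item[\upshape(b)] $I$ has fewer than $\epsilon|J|$ strict elements.
\end{enumerate}
\end{Lem}

\begin{proof}
\emph{Step 1: the cost of a system.} A \emph{system} is a finite family $\cF=(u_j,v_j)_{j\in J}$ of pairs of strict profiles with $u_j\le v_j$ pointwise. A \emph{factorization} of $\cF$ consists of a profiled set $I$, all of whose elements are strict or flat, and maps $T\colon\C^J\to\C^I$, $S\colon\C^I\to\C^J$ such that
\[ST=\id,\qquad T_{ij}\ne0\Rightarrow h_i\le v_j,\qquad S_{ji}\ne0\Rightarrow u_j\le h_i.\]
Let $c(\cF)$ be the least number of strict elements in a factorization.

Taking $I=J$ and $h_j=u_j$ shows that $c(\cF)\le|J|$. Direct sums show that $c$ is subadditive under disjoint unions. Deleting columns of $T$ and rows of $S$ shows that $c$ does not increase on passing to a subfamily. If $k\cF$ denotes $k$ disjoint copies of a nonempty system $\cF$, subadditivity gives the limit
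\[\rho(\cF):=\lim_{k\to\infty}\frac{c(k\cF)}{k|J|},\]
and $\rho(k\cF)=\rho(\cF)$. Moreover,
\begin{equation}\label{eq_lip}
|\rho(\cF)-\rho(\cG)|\le\|\operatorname{law}\cF-\operatorname{law}\cG\|_{\ell_1}.
\end{equation}
To see this, pass to multiples so that both systems have $n$ members, and let $\delta$ be the distance of their laws. Removing at most $\delta n$ members from $\cF$ leaves a subfamily of $\cG$. Thus $c(k\cF)\le c(k\cG)+k\delta n$, and symmetrically.

\emph{Step 2: removing a matrix of rank one.} Let $Z$ be a nonempty finite set and $n\ge2$. Suppose that strict profiles $u_{z,t},v_{z,r}$ satisfy $u_{z,t}\le v_{z,r}$ for all $z\in Z$ and \emph{all} $r,t\in[n]$. Let $\cD_=$, $\cD_<$, $\cD_>$ be the systems of pairs $(u_{z,t},v_{z,r})$ indexed by the triples $(z,r,t)$ with $t=r$, $t<r$, $t>r$, respectively. We claim that
\begin{equation}\label{eq_step}
\rho(\cD_=)\le\frac1n+\frac{n-1}2\big(\rho(\cD_<)+\rho(\cD_>)\big).
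\end{equation}
Let $(I',T',S')$ be a factorization of $\cD_<\sqcup\cD_>$. Put $I:=Z\sqcup I'$, and give $z\in Z$ the strict profile $h_z:=\max_tu_{z,t}$, so that $u_{z,t}\le h_z\le v_{z,r}$ for all $r,t$. Index $\cD_=$ by the pairs $(z,r)$, let $Re_{z,r,t}:=e_{z,t}$ for $t\ne r$, and define
\[Te_{z,r}:=e_z+\sum_{t\ne r}T'e_{z,r,t},\qquad Se_z:=\sum_te_{z,t},\qquad S|_{\C^{I'}}:=-RS'.\]
The triple $(z,r,t)$ has the upper profile of $(z,r)$ and the lower profile of $(z,t)$, so $T$ and $S$ satisfy the support conditions. Also
\[STe_{z,r}=\sum_te_{z,t}-\sum_{t\ne r}e_{z,t}=e_{z,r}.\]
Hence $c(\cD_=)\le|Z|+c(\cD_<)+c(\cD_>)$. Apply this to $k$ copies of $Z$, divide by $kn|Z|$ and let $k\to\infty$ to get \eqref{eq_step}.

\emph{Step 3: systems defined by words.} An \emph{$m$-word} consists of $m$ letters $\su$ and $m$ letters $\sv$, with the $p$-th $\su$ preceding the $p$-th $\sv$ for every $p$. Writing it along a $2m$-element subset of $\N$, in increasing order, splits that set into increasing $m$-tuples $\alpha\le\beta$. Here $\alpha$ carries the letters $\su$ and $\beta$ the letters $\sv$.

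For $L\ge2\max(m_1,m_2)$, fix $(Y_\omega)_{\omega\in\Omega}$ from Lemma \ref{lem_ramsey} and $N$ with all $Y_\omega\subset[N]$. Nondecreasing tuples $\alpha^1\in[N]^{m_1}$ and $\alpha^2\in[N]^{m_2}$ define the profile
\[[\alpha^1,\alpha^2]:=(\alpha^1_1,\dots,\alpha^1_{m_1},\,N+\alpha^2_1,\dots,N+\alpha^2_{m_2},\,2N,2N,\dots).\]
Let $\tau_\nu$ be an $m_\nu$-word for $\nu=1,2$. For $(\omega_1,\omega_2)\in\Omega^2$, write $\tau_\nu$ along $Y_{\omega_\nu}[P_\nu]$, where $P_\nu=[2m_\nu]$, obtaining $\alpha^\nu\le\beta^\nu$. The pairs $([\alpha^1,\alpha^2],[\beta^1,\beta^2])$ form a system $\cF_L(\tau_1,\tau_2)$ indexed by $\Omega^2$. Replacing $P_1,P_2$ by other subsets of $[L]$ of the same sizes changes its law by at most $2/L$. We shall prove that, for all $\tau_1,\tau_2$,
\begin{equation}\label{eq_claim}
\lim_{L\to\infty}\rho(\cF_L(\tau_1,\tau_2))=0.
\end{equation}

\emph{Step 4: induction.} We use induction on the total number of inversions in the two words, an inversion being a $\sv$ and a later $\su$. If $\tau_1$ has no inversion, then a constant tuple lies between $\alpha^1$ and $\beta^1$. So each pair $(u_j,v_j)$ admits a flat profile $h_j$ with $u_j\le h_j\le v_j$, and the cost is $0$. The same holds if $\tau_2$ has no inversion.

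Otherwise each $\tau_\nu$ contains $\sv\su$ in two adjacent places $k_\nu,k_\nu+1$. Interchanging these letters gives an $m_\nu$-word $\tau_\nu'$ with one inversion fewer. Fix $n\ge2$ and let $L\ge2\max(m_1,m_2)+2n$. For $r,t\in[n]$ consider the $2m_\nu$-element set
\begin{align*}
P_\nu(r,t):={}&\{1,\dots,k_\nu-1\}\cup\{k_\nu+2r-2,\;k_\nu+2t-1\}\\
&\cup\{k_\nu+2n,\dots,2m_\nu+2n-2\}.
\end{align*}
Along $Y_\omega[P_\nu(r,t)]$ write $\tau_\nu$ if $t\ge r$, and $\tau_\nu'$ if $t<r$. In both cases the element of $Y_\omega$ in position $k_\nu+2r-2$ receives $\sv$, and the one in position $k_\nu+2t-1$ receives $\su$. The other positions and their letters do not depend on $r,t$. Therefore the lower tuple depends only on $\omega,t$, and the upper tuple only on $\omega,r$. Denote them by $\alpha^\nu(\omega,t)$ and $\beta^\nu(\omega,r)$. We have $\alpha^\nu(\omega,t)\le\beta^\nu(\omega,r)$ for all $r,t$.

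We now run through $[n]$ in opposite directions in the two windows. For $z=(\omega_1,\omega_2)\in Z:=\Omega^2$ put
\begin{align*}
u_{z,t}&:=[\alpha^1(\omega_1,t),\,\alpha^2(\omega_2,n+1-t)],\\
v_{z,r}&:=[\beta^1(\omega_1,r),\,\beta^2(\omega_2,n+1-r)].
\end{align*}
These profiles satisfy the assumptions of Step 2. For fixed $r,t$, the pairs $(u_{z,t},v_{z,r})_{z\in Z}$ arise as in Step 3 from the position sets $P_1(r,t)$ and $P_2(n+1-r,n+1-t)$ and the words
\[(\tau_1,\tau_2)\text{ if }t=r,\qquad(\tau_1',\tau_2)\text{ if }t<r,\qquad(\tau_1,\tau_2')\text{ if }t>r.\]
Averaging over $r,t$, we see that the laws of $\cD_=$, $\cD_<$, $\cD_>$ are within $2/L$ of those of $\cF_L(\tau_1,\tau_2)$, $\cF_L(\tau_1',\tau_2)$, $\cF_L(\tau_1,\tau_2')$, respectively. By \eqref{eq_lip}, \eqref{eq_step} and the inductive hypothesis,
\[\limsup_{L\to\infty}\rho(\cF_L(\tau_1,\tau_2))\le\frac1n.\]
Since $n$ is arbitrary, \eqref{eq_claim} follows.

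\emph{Step 5: conclusion.} Take the alternating words $\tau_\nu=\su\sv\su\sv\cdots\su\sv$. By \eqref{eq_claim}, some system $k\cF_L(\tau_1,\tau_2)=(u_j,v_j)_{j\in J}$ has a factorization $(I,T,S)$ with fewer than $\epsilon|J|$ strict elements. Because the words alternate, $v_j(p)\le u_j(p+1)$ for all $p$. With the profiles $h_j:=u_j$ on $J$, the map $T$ has order $1$ and $S$ has order $0$.
\end{proof}

A finite version of Pe{\l}czy\'nski's decomposition method turns this factorization into an isomorphism.

\begin{Lem}\label{lem_block}
For every type there are profiled sets $D^0,D^1$ with the following properties.
\begin{enumerate}
\item[\upshape(a)] There is an invertible map $U\colon\C^{D^0}\to\C^{D^1}$ such that $U$ and $U^{-1}$ have order $2$.
\item[\upshape(b)] The strict elements of $D^0$ outnumber the elements of $D^1$ which are not almost flat.
\item[\upshape(c)] There are a set $I\subset D^0$, all of whose elements are strict or flat, and a projection $Q$ on $\C^I$ of order $1$ such that $\sum_{i\in I\text{ strict}}Q_{ii}\le-1$.
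\end{enumerate}
\end{Lem}

\begin{proof}
Put $m:=m_1$. Take $J,I,T,S$ from Lemma \ref{lem_compress} with $\epsilon=1/m$, and let $Q:=\id-TS$. Then $Q^2=Q$, $SQ=0$ and $QT=0$. For $0\le l\le m$ and a profile $h$, define the profile
\[(\theta_lh)(p):=\begin{cases}0,&p\le l,\\h(p-l),&l<p\le m,\\h(p),&p>m.\end{cases}\]
Let $J_l,I_l$ be copies of $J,I$ with $\theta_l$ applied to all profiles. The operation $\theta_l$ preserves the relation ``$h'(p)\le h(p+1)$ for all $p$''. So $T,S,TS,Q$ have order $1$ at every level $l$. Moreover,
\[(\theta_{l+1}h)(p)\le(\theta_lh)(p)\le(\theta_{l+1}h)(p+1),\]
so the identifications between neighbouring levels have order $1$ in both directions. Put
\[D^0:=J_0\sqcup I_0\sqcup\dots\sqcup I_{m-1},\qquad D^1:=I_0\sqcup\dots\sqcup I_{m-1}\sqcup J_m.\]
Define $U(x,y_0,\dots,y_{m-1}):=(z_0,\dots,z_{m-1},x')$ by
\[z_0=Tx+Qy_0,\qquad z_l=TSy_{l-1}+Qy_l\quad(0<l<m),\qquad x'=Sy_{m-1}.\]
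The two spaces have the same dimension, and the inverse of $U$ is given by
\[x=Sz_0,\qquad y_l=Qz_l+TSz_{l+1}\quad(l<m-1),\qquad y_{m-1}=Qz_{m-1}+Tx'.\]
This proves (a).

All elements of $J_m$ are flat, and $\theta_l$ maps flat profiles to almost flat ones. Hence fewer than $m\epsilon|J|=|J|$ elements of $D^1$ are not almost flat. All elements of $J_0$ are strict, so (b) holds.

For (c) we use $I=I_0$. If $T_{ij}S_{ji}\ne0$ and $p$ is the first point of either window, then
\[h_i(p)\le h_j(p+1)<h_j(p+2)\le h_i(p+2),\]
so $i$ is not flat. Thus, with $B$ the set of strict elements of $I$,
\[\sum_{i\in B}Q_{ii}=|B|-\operatorname{tr}(TS)=|B|-|J|\le-1.\qedhere\]
\end{proof}

We now assemble the blocks. Choose a sequence $(\mu_n,\kappa_n)_{n\in\N}$ in which every pair consisting of a type and a natural number occurs infinitely often. Let $D_n^0,D_n^1,U_n,I^{(n)},Q_n$ be the objects of Lemma \ref{lem_block} for the type $\mu_n$, with all the sets $D_n^0,D_n^1$ taken pairwise disjoint. Put
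\[D_n:=D_n^0\cup D_n^1,\qquad D:=\bigcup_nD_n,\qquad d_n:=|D_1|+\dots+|D_n|.\]
For elements of $D_n$, the words strict, flat and almost flat refer to $\mu_n$. Define the K\"othe matrix $A$ by
\[a_{i,p}:=M_n^{\,2^p\,n^{h_i(p)}}\qquad(i\in D_n,\ p\in\N).\]
Here $M_n$ is chosen recursively so that it exceeds the $\ell_1$-operator norms of $U_n,U_n^{-1},Q_n$ and satisfies
\begin{equation}\label{eq_M}
M_n\ge2^nd_n^2,\qquad M_n\ge a_{j,n}\quad(j\in D_1\cup\dots\cup D_{n-1}).
\end{equation}
Then
\begin{equation}\label{eq_A}
a_{i,1}\ge M_n^2\quad(i\in D_n),\qquad a_{i,p}^2\le a_{i,p+1},\qquad\sum_{i\in D}\frac{a_{i,p}}{a_{i,p+1}}\le\sum_{i\in D}\frac1{a_{i,1}}<\infty.
\end{equation}

\begin{Lem}\label{lem_sep}
Let $g\colon D\times D\to[0,\infty)$ satisfy
\begin{equation}\label{eq_g}
\forall p\;\exists q,C\;\forall i,j\quad g(i,j)\,a_{i,p}\le Ca_{j,q}.
\end{equation}
Then there are a type $\mu$ and constants $C_0,n_0$ such that
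\[g(i,j)g(j,i)\le C_0/M_n\]
whenever $n\ge n_0$, $i\in D_n$, and one of the following holds:
\begin{enumerate}
\item[\upshape($\alpha$)] $j\in D_1\cup\dots\cup D_{n-1}$;
\item[\upshape($\beta$)] $\mu_n=\mu$, $j\in D_n$, $j$ is strict and $i$ is almost flat.
\end{enumerate}
\end{Lem}

\begin{proof}
The function $G(i,j):=g(i,j)g(j,i)$ is symmetric. By \eqref{eq_g}, $g(j,i)\le Ca_{i,r}$ for some fixed $r$. By \eqref{eq_A}, $a_{i,r}a_{i,p}\le a_{i,\max(p,r)+1}$. Using \eqref{eq_g} again, we find an increasing function $\phi\colon\N\to\N$ with $\phi(p)>p$ and constants $C_p$ such that
\begin{equation}\label{eq_G}
G(i,j)\le C_p\,\frac{a_{j,\phi(p)}}{a_{i,p}}\qquad(i,j\in D,\ p\in\N).
\end{equation}
In case ($\alpha$), for $n\ge\phi(1)$, this gives $G(i,j)\le C_1M_n/M_n^2$ by \eqref{eq_M} and \eqref{eq_A}.

For ($\beta$), put $\psi(p):=\phi(\phi(p)+1)$ and
\[m_1:=\psi(\psi(1)),\qquad m_2:=\psi(\psi(m_1+1)),\qquad\mu:=(m_1,m_2).\]
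Let $i,j$ be as in ($\beta$). We claim that, for some $p\le m_1+m_2$,
\begin{equation}\label{eq_gap}
h_i(p)>h_j(\phi(p))\quad\text{or}\quad h_j(p)>h_i(\phi(p)).
\end{equation}
Otherwise, whenever $p$ and $\psi(p)$ lie in the same window, we have
\[h_i(p)\le h_j(\phi(p))<h_j(\phi(p)+1)\le h_i(\psi(p)).\]
If $p$ is the first point of either window, then $p,\psi(p),\psi(\psi(p))$ all lie in that window. So $h_i$ takes at least three values on each window, although $i$ is almost flat. This proves the claim.

Suppose that the first inequality in \eqref{eq_gap} holds, and put $b:=h_j(\phi(p))$. For $n\ge2^{\phi(m_1+m_2)}$ we get
\[\frac{a_{j,\phi(p)}}{a_{i,p}}\le M_n^{(2^{\phi(p)}-2n)n^b}\le\frac1{M_n},\]
so $G(i,j)\le C_p/M_n$. If the second inequality holds, use \eqref{eq_G} with $i$ and $j$ interchanged. Thus $C_0:=\max_{1\le p\le m_1+m_2}C_p$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_qe}]
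For $\Gamma\subset\N$ let
\[D(\Gamma):=\bigcup_{\kappa_n\notin\Gamma}D_n^0\;\cup\bigcup_{\kappa_n\in\Gamma}D_n^1,\qquad E_\Gamma:=\lambda\big((a_{i,p})_{i\in D(\Gamma),\,p\in\N}\big).\]
By \eqref{eq_A} and Theorem \ref{th_cias}(a), each $E_\Gamma$ is isomorphic as a Fr\'echet ${}^*$-algebra to a closed commutative ${}^*$-subalgebra of $\ldss$. In particular we may regard $X:=E_\emptyset$ as a closed subspace of $s$.

Let $R$ be a block diagonal matrix whose $n$-th block acts between subsets of $D_n$, has order $2$, and has $\ell_1$-operator norm at most $M_n$. Then $R$ is continuous, since
\begin{equation}\label{eq_cont}
|Re_j|_{A,p}\le M_na_{j,p+2}\le a_{j,p+3}\qquad(j\in D_n).
\end{equation}
Taking the blocks $U_n^{\pm1}$ for $\kappa_n\in\Gamma$ and identity blocks otherwise, we see that $E_\Gamma\cong X$ as Fr\'echet spaces for every $\Gamma$.

(i) Suppose that $\kappa\in\Gamma'\setminus\Gamma$. We show that no topological embedding $E_\Gamma\to E_{\Gamma'}$ has the form $e_j\mapsto\lambda_je_{\sigma(j)}$ with an injection $\sigma\colon D(\Gamma)\to D(\Gamma')$.

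Given such an embedding, put $g_1(\sigma(j),j):=|\lambda_j|$ and $g_2(j,\sigma(j)):=|\lambda_j|^{-1}$ for $j\in D(\Gamma)$, and let $g_1,g_2$ vanish elsewhere on $D\times D$. The embedding and its inverse are continuous, so $g:=g_1+g_2$ satisfies \eqref{eq_g}. Moreover,
\[g(\sigma(j),j)\,g(j,\sigma(j))\ge1\qquad(j\in D(\Gamma)).\]
Take $\mu,C_0,n_0$ from Lemma \ref{lem_sep}, and choose $n\ge n_0$ with $2^n>C_0$ and $(\mu_n,\kappa_n)=(\mu,\kappa)$. Then
\[D(\Gamma)\cap D_n=D_n^0,\qquad D(\Gamma')\cap D_n=D_n^1,\]
and $C_0/M_{n'}<1$ for all $n'\ge n$. If $j\in D_n^0$ and $\sigma(j)\in D_{n'}$ with $n'\ne n$, then case ($\alpha$), applied to the larger of $n,n'$, gives a contradiction. So $\sigma(D_n^0)\subset D_n^1$. By case ($\beta$), $\sigma$ sends the strict elements of $D_n^0$ to elements which are not almost flat. This contradicts Lemma \ref{lem_block}(b).

Now fix continuum many subsets $\Gamma$ of $\N$, none contained in another. For example, take $\{2k\colon k\in\Theta\}\cup\{2k-1\colon k\in\N\setminus\Theta\}$ for $\Theta\subset\N$. The canonical bases of the spaces $E_\Gamma$, transferred to $X$, satisfy (i).

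(ii) The minimal idempotents of $E_\Gamma$ are the vectors $e_j$. Hence an algebra isomorphism $\Phi\colon E_\Gamma\to E_{\Gamma'}$ satisfies $\Phi e_j=e_{\sigma(j)}$ for a bijection $\sigma$. From $\Phi(\xi e_j)=\Phi(\xi)e_{\sigma(j)}$ we see that $\Phi$ permutes coordinates. By the closed graph theorem it is a topological isomorphism. By the proof of (i), this forces $\Gamma=\Gamma'$.

(iii) Let $Q$ act on $X$ as $Q_n$ on the coordinates in $I^{(n)}$, and as zero outside $I^\infty:=\bigcup_nI^{(n)}$. By \eqref{eq_cont}, $Q$ is a continuous projection. Suppose that its range has a basis $(x_k)$ with coefficient functionals $x_k'$, and put $y_k:=x_k'\circ Q$. For $i,j\in I^\infty$ define
\[g(i,j):=\sum_k|x_k(i)|\,|y_k(e_j)|,\qquad c_{ik}:=x_k(i)\,y_k(e_i),\]
and extend $g$ by zero to $D\times D$. By \eqref{eq_DM} and the continuity of $Q$,
\[g(i,j)a_{i,p}\le\sum_k|y_k(e_j)|\,|x_k|_{A,p}\le Ca_{j,q},\]
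so \eqref{eq_g} holds. Each $x_k$ is supported in $I^\infty$, and therefore
\[\sum_{i\in I^\infty}c_{ik}=y_k(x_k)=1,\qquad\sum_kc_{ik}=Q_{ii},\qquad\sum_k|c_{ik}c_{jk}|\le g(i,j)g(j,i).\]
All these series converge absolutely.

Take $\mu,C_0,n_0$ from Lemma \ref{lem_sep} and any $n\ge n_0$ with $\mu_n=\mu$. Let $B$ be the set of strict elements of $I^{(n)}$, and put $z_k:=\sum_{j\in B}c_{jk}$. By Lemma \ref{lem_block}(c),
\[\sum_kz_k=\sum_{j\in B}Q_{jj}\le-1.\]
On the other hand, every $i\in I^\infty\setminus B$ either lies in another block or is a flat element of $D_n$. So Lemma \ref{lem_sep} and \eqref{eq_M} give
\[\sum_k|z_k|\,|1-z_k|\le\sum_{j\in B}\;\sum_{i\in I^\infty\setminus B}g(i,j)g(j,i)\le C_0\sum_{n'\ge n}\frac{d_{n'}^2}{M_{n'}}\le C_02^{1-n}.\]
Every complex number $z$ satisfies $-\operatorname{Re}z\le|z|\,|1-z|$, because $|1-z|\ge1$ when $\operatorname{Re}z\le0$. Hence $1\le C_02^{1-n}$. Since $n$ can be taken arbitrarily large, this is a contradiction, and the range of $Q$ has no basis.
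\end{proof}

\end{document}
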